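\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}

\title{The Chromatic Number of the Plane is attained over a quadratic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give explicit integers $d$ for which the points of the plane with coordinates in $\Q(\sqrt d)$ require as many colors as the whole plane. In particular, there are $6$-chromatic unit distance graphs with coordinates in a quadratic field. This follows from a local--global principle for coloring the plane over a number field.
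\end{abstract}
\maketitle

\section{\bf Introduction}

Nelson's problem from 1950 asks how few colors suffice for the points of the plane if points at distance $1$ must always be colored differently. Such a coloring is called \emph{proper}, and the least number of colors is written $\chi(\E^2)$. The Moser spindle and a hexagonal tiling give $4\le\chi(\E^2)\le7$; see \cite{soifer}. In 2018 de Grey \cite{degrey} raised the lower bound to $5$, and Exoo and Ismailescu \cite{EI} found a second proof. A recent preprint of OpenAI \cite{openai} shows that $\chi(\E^2)\ge6$.

De Grey's graph has coordinates in $\Q(\sqrt3,\sqrt5,\sqrt7,\sqrt{11})$, and that of Exoo and Ismailescu in $\Q(\sqrt3,\sqrt{11},\sqrt{247})$. The latter authors asked for the smallest field that requires five colors. The argument of \cite{openai} works with all real algebraic numbers and exhibits no finite graph. More generally, determining $\chi(K^2)$ for a number field $K$ is an old problem \cite[Problem 11.6]{soifer}.

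Woodall \cite{woodall} proved that $\chi(\Q^2)=2$. Quadratic fields were studied by Johnson, Fischer, Moorhouse and Madore \cite{johnson,fischer,moorhouse,madore}, and $\Q(\sqrt d)^2$ is known to be $4$-colorable for squarefree $d\not\equiv47,143,167\pmod{168}$. Davies \cite{davies} proved that $\chi(\E^n)=\chi(\Q^n)$ for $n\ge5$ and that $\chi(\E^4)$ is attained over a quadratic field. He conjectured the latter for $\E^3$, but suspected that the plane might need a more complicated field. He also asked whether any quadratic plane needs five colors, and whether all of them are $6$-colorable.

We show that one quadratic field already contains the whole of Nelson's problem. Call a positive integer $d$ \emph{$B$-admissible} if $d\equiv7\pmod 8$ and $d$ is a quadratic nonresidue modulo every prime $p\le B$ with $p\equiv3\pmod4$.

\begin{theorem}\label{main}
If $d$ is $83$-admissible, then
\[
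\chi\bigl(\Q(\sqrt d)^2\bigr)=\chi(\E^2).
\]
One such integer is $d=8\cdot3\cdot7\cdot11\cdot19\cdot23\cdot31\cdot43\cdot47\cdot59\cdot67\cdot71\cdot79\cdot83-1$. Moreover, $\chi(\Q(\sqrt d)^2)\ge5$ if $d$ is $31$-admissible, for instance $d=2351$, and $\chi(\Q(\sqrt d)^2)\ge6$ if $d$ is $59$-admissible, for instance $d=30623$.
\end{theorem}

So the least degree of a real field that requires five colors, or six, is $2$. Also, all real quadratic planes are $6$-colorable if and only if $\chi(\E^2)=6$. We use the bound $\chi(\E^2)\ge6$ of \cite{openai} only for the statements about six colors.

Theorem \ref{main} is a special case of a result about number fields. Let $K$ be a number field in which $-1$ is not a square, and put $L=K(i)$. Over each completion $K_v$, two points of $K_v^2$ are adjacent if their difference $(x,y)$ satisfies $x^2+y^2=1$. The place $v$ is \emph{anisotropic} if $-1$ is not a square in $K_v$. For $k\ge2$, call an anisotropic place \emph{$k$-critical} if it is real, or ramifies in $L$, or has a residue field of order at most $4(k-1)^2-3$. There are finitely many such places.

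For a finite set $S$ of places, let $\Gamma_S$ be the graph on $\prod_{v\in S}K_v^2$ in which two points are adjacent when they are adjacent in every factor. If $S$ is empty, this is one vertex with a loop.

\begin{theorem}\label{localglobal}
Let $S$ be the set of $k$-critical places of $K$. Then $K^2$ has a proper $k$-coloring if and only if $\Gamma_S$ has one.
\end{theorem}

The same method proves Davies's conjecture in dimension three.

\begin{theorem}\label{space}
There is a $B$ such that $\chi(\Q(\sqrt d)^3)=\chi(\E^3)$ for every $B$-admissible $d$.
\end{theorem}

A coloring of $\Gamma_S$ pulls back to $K^2$ along the diagonal map, so one half of Theorem \ref{localglobal} is immediate. The other half rests on three assertions, which are made precise in the sections devoted to them.

\smallskip
{\bf (a)} \emph{If a rotation invariant measure on the characters of $K^2$ gives no mass to the characters coming from the anisotropic places, then it is a multiple of Haar measure.}

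\smallskip
{\bf (b)} \emph{A proper $k$-coloring of $K^2$ gives random color weights which extend continuously to the restricted product of the planes over all anisotropic places, and which remain proper there.}

\smallskip
{\bf (c)} \emph{If these weights are averaged over the places that are not $k$-critical, then choosing a color of weight at least $1/k$ at each point gives a proper coloring.}

\smallskip
The passage from (a) to (b), through an invariant random coloring and its continuous part, is the method of \cite{openai}. The analogue of (a) for the field of all algebraic numbers is \cite[Theorem 2.3]{openai}. A number field has far fewer rotations, and its finite places contribute further invariant measures, so we need a different proof. Ours adapts a pigeonhole argument that Einsiedler and Fish \cite{EF} used on the circle (see also Lindenstrauss \cite{lindenstrauss}), and combines it with conditional measures in the manner of Host \cite{host}. Assertion (c) is a form of the expander mixing lemma.

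We keep the following notation throughout. We identify $K^2$ with $L$, write $z\mapsto\bar z$ for the nontrivial automorphism of $L/K$, and put $D=[L:\Q]$. The unit vectors form the group
\[
T=\{t\in L:t\bar t=1\}.
\]
Let $\NN$ be the set of anisotropic places. For $v\in\NN$ the plane $K_v^2$ is the field $L_v=K_v(i)$, and its unit vectors form a compact group $T_v$. We put $T_S=\prod_{v\in S}T_v$ for $S\subseteq\NN$. The ring of integers of $L$ is $\OO$.

Let $\A$ be the adele ring of $L$ and $\psi=\prod_w\psi_w$ its standard additive character; see \cite{weil} for this and the other basic facts about number fields that we use. The compact group $X=\A/L$ is the dual of the discrete group $L$, with the class of $a$ acting by $z\mapsto\psi(az)$. Let $G\subset\A$ consist of the adeles that vanish at all places not above $\NN$. Thus $G$ is the restricted product of the $L_v$, $v\in\NN$. It is $\sigma$-compact and maps injectively to $X$, and we denote its image by $X_0$. The group $T$ acts on $\A$, $X$ and $X_0$ by multiplication.

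\section{\bf Proof of assertion (a)}

For a finite Borel measure $\mu$ on $X$ and $z\in L$, write $\hat\mu(z)=\int x(z)\,d\mu(x)$.

\begin{claim}\label{rigidity}
Let $\mu$ be a finite $T$-invariant Borel measure on $X$ with $\mu(X_0)=0$. Then $\hat\mu(z)=0$ for all nonzero $z\in L$.
\end{claim}

We may assume that $\mu$ is a probability measure. Fix a prime $\p$ of $L$ with $\p\ne\bar\p$. We regard the completion $L_\p$ and its ring of integers $H=\OO_\p$ as subgroups of both $\A$ and $X$. The main task is to show that $\mu$ has no atoms along the cosets of $H$.

Let $\widehat\OO$ be the ring of integral finite adeles, and let $F_\infty$ be a half-open fundamental parallelepiped for $\OO$ in $L\otimes\R$. Each $x\in X$ has a unique representative $a(x)\in F_\infty\times\widehat\OO$. Let $b(x)\in\OO_\p$ be the $\p$-component of $a(x)$.

\begin{claim}\label{irrational}
For $\mu$-almost every $x$ we have $b(x)\notin L$.
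\end{claim}

\begin{proof}
Let $\A'$ be the group of adeles with $\p$-component zero, and let $X'$ be its image in $X$. If $b(x)=r\in L$, then $a(x)-r\in\A'$, so $x\in X'$. The map $\A'\to X'$ is a continuous $T$-equivariant bijection from a $\sigma$-compact space, hence a Borel isomorphism. So the restriction of $\mu$ to $X'$ lifts to a finite $T$-invariant measure $\mu'$ on $\A'$.

Let $w$ be a place of $L$ not above $\NN$. Then $w\ne\bar w$, and weak approximation gives $t=\alpha/\bar\alpha\in T$ with $|t|_w>1$. The sets $\{a:|t|_w^n\le|a_w|_w<|t|_w^{n+1}\}$, $n\in\Z$, are disjoint and have equal $\mu'$-measure, so they are null. Hence $a_w=0$ almost everywhere. Thus $\mu'$ is carried by $G$, and $\mu(X')=\mu(X_0)=0$.
\end{proof}

Put $\delta=1/(10D)$. For an integer $m\ge1$, to be chosen later, let $Q$ be the norm of $\p^m$ and put
\[
I_n(x)=\{x'\in X: b(x')\equiv b(x)\pmod{\p^{mn}}\}.
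\]

\begin{claim}\label{pigeon}
Let $\nu$ be a $T$-invariant probability measure on $X$. If $\nu(I_n(x))\ge Q^{-3\delta n}$ for all large $n$, then $b(x)\in L$.
\end{claim}

\begin{proof}
Implied constants here do not depend on $n$. Let $M_n=\lfloor Q^{3\delta n}\rfloor+1$ and $t_j=(j+i)/(j-i)\in T$. For large $n$ the measures of the sets $t_jI_n(x)$, $1\le j\le M_n$, add up to more than $1$. Hence $t_jx'=t_lx''$ for some $j\ne l$ and $x',x''\in I_n(x)$. Multiplying by $(j-i)(l-i)$ gives $\alpha x'=\bar\alpha x''$, where $\alpha=(j+i)(l-i)$. Therefore
\[
\beta_n=\alpha\,a(x')-\bar\alpha\,a(x'')
\]
belongs to $L$. Its finite components are integral, so $\beta_n\in\OO$, and its complex embeddings have modulus $O(M_n^2)$. Put $\gamma_n=\alpha-\bar\alpha=2i(l-j)\ne0$. The $\p$-components give
\begin{equation}\label{cong}
\gamma_n b(x)\equiv\beta_n\pmod{\p^{mn}}.
\end{equation}
It follows that $\gamma_{n+1}\beta_n-\gamma_n\beta_{n+1}$ lies in $\p^{mn}$, an ideal of norm $Q^n$. The norm of this element is $O(M_{n+1}^{3D})=O(Q^{0.9n})$, so the element is zero for large $n$. Thus $\beta_n/\gamma_n$ is eventually a fixed $r\in L$.

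The norm of $\gamma_n$ is $O(Q^{0.3n})$, so its $\p$-adic valuation is at most $0.3mn+O(1)$. By \eqref{cong}, the valuation of $b(x)-r$ is at least $0.7mn-O(1)$ for all large $n$. Hence $b(x)=r$.
\end{proof}

For a probability measure $\nu$ on $X$, let $\nu_x$ be its conditional measure on the coset $x+H$, obtained by disintegrating over the compact metrizable group $X/H$. It depends only on the coset.

\begin{claim}\label{noatoms}
For $\mu$-almost every $x$, the measure $\mu_x$ has no atoms.
\end{claim}

\begin{proof}
Otherwise the Borel set $Z=\{x:\mu_x(\{x\})>0\}$ has positive measure. It meets every coset of $H$, and hence every coset of $L_\p$, in a countable set. The countable group $T$ permutes the cosets of $L_\p$, so $\bigcup_{t\in T}tZ$ has the same property. Let $\nu$ be the normalized restriction of $\mu$ to this union. Then $\nu$ is $T$-invariant, and $\nu_x(\{x\})>0$ for $\nu$-almost every $x$. We will show that the hypothesis of Claim \ref{pigeon} holds on a set of positive $\nu$-measure, which contradicts Claim \ref{irrational}.

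\emph{Step 1: a rotation that expands strongly only at $\p$.} Let $\|\cdot\|$ be the norm on $L\otimes\R$ given by the largest modulus of an archimedean component. By Dirichlet's unit theorem, there is a constant $C_0$ such that every nonzero principal ideal has a generator whose complex embeddings have moduli within a factor $C_0$ of each other. There is also a constant $C_1$ such that, for every $\eta>0$, a Borel subset of $L\otimes\R$ of diameter at most $\eta$ splits into at most $C_1$ Borel sets of diameter at most $\eta/C_0$. Both constants depend only on $L$.

Choose a multiple $m$ of the class number so large that $2C_1\le Q^\delta$. Let $\pi$ be a generator of $\p^m$ as above, and put $u=\bar\pi/\pi\in T$. Then $\|u\|\le C_0$, the valuation of $u$ at $\p$ is $-m$, and $u$ is integral at every other prime.

\emph{Step 2: a large set meeting each coset at most once.} For $r\ge0$, the set
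\[
Y_r=\{x:\ \nu_x(\{x\})>\tfrac12\,\nu_x(x+u^{-r}H)\}
\]
meets every coset of $u^{-r}H$ at most once. The groups $u^{-r}H$ decrease to $\{0\}$, so the sets $Y_r$ increase to a set of full measure. Hence for large $r$ there is a compact set $Y\subseteq u^rY_r$ with $\nu(Y)>1-\delta$. It satisfies $(Y-Y)\cap H=\{0\}$.

For $\eta>0$ and a nonzero ideal $\mathfrak m$ of $\OO$ prime to $\p$, put
\[
W=\{\xi\in L\otimes\R:\|\xi\|\le\eta\}\times\mathfrak m\widehat\OO .
\]
These are compact neighborhoods of $0$ in $\A$. They form a downward directed family with intersection $H$. The adeles $\xi$ with $\xi_\p\notin\p^m\OO_\p$ and with image in $Y-Y$ form a closed set disjoint from $H$. By compactness we can therefore fix $W$ such that
\begin{equation}\label{transversal}
\text{if $\xi\in W$ has image in $Y-Y$, then }\xi_\p\in\p^m\OO_\p .
\end{equation}

\emph{Step 3: a sequence of partitions.} Call a Borel set $E\subseteq X$ \emph{$n$-small} if $u^n(a(x)-a(x'))\in W$ for all $x,x'\in E$. In that case $E\subseteq I_n(x)$ for each $x\in E$. Since $F_\infty\times\widehat\OO$ is relatively compact, $X$ has a finite partition $\mathcal P_0$ into $0$-small sets.

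Given a partition $\mathcal P_n$ into $n$-small sets, we refine each $E\in\mathcal P_n$ as follows. Split $E$ into $E'=\{x\in E:u^nx\in Y\}$ and $E''=E\setminus E'$. Split each of these into at most $C_1$ parts on which the archimedean component of $u^na(x)$ varies by at most $\eta/C_0$. The $\p$-component of $u^na(x)$ is constant modulo $\OO_\p$ on $E$, and by \eqref{transversal} it is constant modulo $\p^m\OO_\p$ on $E'$. Split each part of $E''$ into at most $Q$ parts on which it is constant modulo $\p^m\OO_\p$ too. By the properties of $u$, all the resulting sets are $(n+1)$-small. They form $\mathcal P_{n+1}$.

\emph{Step 4: counting.} The set $J_n(x)=\{0\le j<n:u^jx\notin Y\}$ is constant on each member of $\mathcal P_n$. A given set $J$ occurs for at most $|\mathcal P_0|\,C_1^nQ^{|J|}$ members. So the number of members with $|J_n|\le\delta n$ is at most
\[
|\mathcal P_0|\,(2C_1)^nQ^{\delta n}\le|\mathcal P_0|\,Q^{2\delta n}.
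\]
Those among them of measure less than $Q^{-3\delta n}$ have total measure at most $|\mathcal P_0|\,Q^{-\delta n}$. By the Borel--Cantelli lemma, for $\nu$-almost every $x$ and all large $n$,
\[
|J_n(x)|\le\delta n\quad\text{implies}\quad\nu(I_n(x))\ge Q^{-3\delta n}.
\]
By Birkhoff's theorem, $|J_n(x)|/n$ converges almost everywhere to a function with integral $\nu(X\setminus Y)<\delta$. The limit is less than $\delta$ on a set of positive measure, and almost every point of this set satisfies the hypothesis of Claim \ref{pigeon}.
\end{proof}

\begin{proof}[Proof of Claim \ref{rigidity}]
Choose $x$ according to $\mu$ and then $x'$ according to $\mu_x$. Let $\rho$ be the distribution of $x-x'\in H$. By Claim \ref{noatoms}, $\rho(\{0\})=0$. For $z\ne0$ and $s\in Tz$, invariance and the Cauchy--Schwarz inequality give
\begin{equation}\label{hostineq}
|\hat\mu(z)|^2=|\hat\mu(s)|^2\le\int|\hat\mu_x(s)|^2\,d\mu(x)=\int_H\psi_\p(sh)\,d\rho(h).
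\end{equation}
Weak approximation at $\p$ and $\bar\p$ shows that the elements $\alpha/\bar\alpha$ are dense in $L_\p$, and so $Tz$ is dense. The last integral in \eqref{hostineq} is continuous in $s$, so it is at least $|\hat\mu(z)|^2$ for every $s\in L_\p$. Average over $s\in\p^{-n}\OO_\p$. For each $h\neq0$ the average of $\psi_\p(sh)$ is zero once $n$ is large. Letting $n\to\infty$ gives $|\hat\mu(z)|^2\le\rho(\{0\})=0$.
\end{proof}

\section{\bf Proof of assertion (b)}

Suppose that $L$ has a proper $k$-coloring. The proper colorings $\omega:L\to\{1,\dots,k\}$ form a compact metrizable space $\Omega$, on which the group $L\rtimes T$ of translations and rotations acts. This group is solvable, hence amenable, so it preserves a Borel probability measure $\PP$ on $\Omega$. Translation by $z\in L$ gives a unitary operator $U_z$ on $L^2(\PP)$. Let $f_j$ be the indicator of the event $\omega(0)=j$, so that $U_zf_j$ is the indicator of $\omega(z)=j$. The functions $f_j$ are $T$-invariant, and
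\begin{equation}\label{proper}
f_1+\dots+f_k=1,\qquad\langle U_1f_j,f_j\rangle=0.
\end{equation}

Embed $L$ diagonally in $G$. The characters of $G$ are the maps $y\mapsto\psi(ay)$ with $a\in G$, and their restrictions to $L$ are the points of $X_0$. Since $G\to X$ is injective, only the trivial character of $G$ is trivial on $L$. Hence $L$ is dense in $G$.

Let $\HH$ consist of those $f\in L^2(\PP)$ for which $z\mapsto U_zf$ is norm continuous in the topology that $G$ induces on $L$. This is a closed, translation invariant subspace. Let $\Pi$ be the orthogonal projection onto it. The next claim holds for any action of $L\rtimes T$ that preserves a probability measure.

\begin{claim}\label{extension}
The space $\HH$ is $L^2(\mathcal B)$ for a sub-$\sigma$-algebra $\mathcal B$, so $\Pi$ is a conditional expectation. On $\HH$ the translations extend to a strongly continuous unitary representation $(U_y)_{y\in G}$, which preserves constants, distributions, and maxima and minima of real functions. If $f,f'\in L^2(\PP)$ are $T$-invariant and $z\in L$ is nonzero, then
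\begin{equation}\label{correlation}
\langle U_{tz}\Pi f,\Pi f'\rangle=\langle U_zf,f'\rangle\qquad\text{for all }t\in T_\NN .
\end{equation}
\end{claim}

\begin{proof}
The space $\HH$ contains $1$ and is closed under complex conjugation and under $f\mapsto|f|$. A closed subspace with these properties is of the form $L^2(\mathcal B)$. For $f\in\HH$ the map $z\mapsto U_zf$ is uniformly continuous, so it extends to $G$. The stated properties of $U_y$ follow by taking limits in $L^2$.

For $f\in L^2(\PP)$ let $\sigma_f$ be its spectral measure on $X$, defined by $\hat\sigma_f(z)=\langle U_zf,f\rangle$. If $\sigma_f$ is carried by $X_0$, it is the image of a finite measure on $G$. Then $\hat\sigma_f$ is continuous in the topology of $G$, and so $f\in\HH$. Conversely, if $f\in\HH$, then Bochner's theorem applied to $y\mapsto\langle U_yf,f\rangle$ shows that $\sigma_f$ is the image of a measure on $G$. Thus $\Pi$ is the spectral projection of the set $X_0$.

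If $f$ is $T$-invariant, then so is $\sigma_f$. The spectral measure of $f-\Pi f$ is the restriction of $\sigma_f$ to $X\setminus X_0$, and Claim \ref{rigidity} applies to it. Hence $\langle U_z\Pi f,\Pi f\rangle=\langle U_zf,f\rangle$ for $z\ne0$. The $T$-invariant functions form a complex vector space, so polarization gives $\langle U_z\Pi f,\Pi f'\rangle=\langle U_zf,f'\rangle$. The right side is unchanged when $z$ is multiplied by $t\in T$. This proves \eqref{correlation} for $t\in T$.

By Hilbert's Theorem 90, every element of $T_v$ has the form $\alpha_v/\bar\alpha_v$. Weak approximation then shows that $T$ is dense in $T_\NN$ for the product topology, which is the topology induced by $G$. So \eqref{correlation} follows by continuity.
\end{proof}

In particular, the weights $U_y\Pi f_j$ are nonnegative and add up to $1$ at each $y\in G$. If $y-y'\in T_\NN$, then almost surely no color has positive weight at both $y$ and $y'$.

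\section{\bf Proof of assertion (c)}

For a finite place $v\in\NN$, let $\OO_v$ be the ring of integers of $L_v$. It contains $T_v$. All integrals over compact groups are taken with respect to Haar probability measure.

\begin{claim}\label{sums}
Let $v\in\NN$ be finite and unramified in $L$, with residue field $\F_q$. Every nontrivial additive character $\theta$ of $\OO_v$ satisfies
\[
\Bigl|\int_{T_v}\theta(t)\,dt\Bigr|\le\frac{2\sqrt q}{q+1}.
\]
\end{claim}

\begin{proof}
Let $\varpi$ be a uniformizer of $K_v$, so that $\OO_v/\varpi\OO_v=\F_{q^2}$. Reduction maps $T_v$ onto the group of the $q+1$ elements of norm $1$ in $\F_{q^2}$. Let $n\ge1$ be least such that $\theta$ is trivial on $\varpi^n\OO_v$.

If $n=1$, we use the known fact that the sum of a nontrivial additive character of $\F_{q^2}$ over the elements of norm $1$ has modulus at most $2\sqrt q$. This is a form of Weil's bound for Kloosterman sums; see \cite{li}.

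Let $n\ge2$. Then $\theta(\varpi^{n-1}s)=\theta_0(\Tr(cs))$ for some $c\in\F_{q^2}^\times$ and a nontrivial character $\theta_0$ of $\F_q$, where $s$ is read modulo $\varpi$. The map $1+\varpi^{n-1}s\mapsto s\bmod\varpi$ is a homomorphism from $T_v\cap(1+\varpi^{n-1}\OO_v)$ to the line $\{s\in\F_{q^2}:\bar s=-s\}$. It is onto, because $(1+\varpi^{n-1}e)/(1+\varpi^{n-1}\bar e)$ maps to $e-\bar e$. On the coset of this subgroup through $t$ we have
\[
\theta\bigl(t(1+\varpi^{n-1}s)\bigr)=\theta(t)\,\theta_0\bigl(s(ct-\bar c\bar t)\bigr).
\]
The average over the coset is therefore zero unless $ct=\bar c\bar t$ in $\F_{q^2}$, that is, $t^2=\bar c/c$. At most two residues $t$ satisfy this, so the integral has modulus at most $2/(q+1)$.
\end{proof}

Let $S$ be the set of $k$-critical places. If $v\in\NN\setminus S$, then $q\ge4(k-1)^2-2$, and so $(q+1)^2>4(k-1)^2q$. Since $2\sqrt q/(q+1)$ decreases with $q$, there is a number
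\[
\lambda<\frac1{k-1}
\]
which bounds the integrals in Claim \ref{sums} for all $v\in\NN\setminus S$.

Consider the subgroups $G_S=\prod_{v\in S}L_v$ and $R=\prod_{v\in\NN\setminus S}\OO_v$ of $G$. The second is compact and contains $T_{\NN\setminus S}$. The functions in $\HH$ fixed by $R$ form a closed subspace that contains $1$ and is closed under conjugation and absolute values. So the projection $\Pi'=\int_RU_y\,dy$ of $\HH$ onto this subspace is again a conditional expectation. It commutes with every $U_y$. Like Claim \ref{extension}, the next claim holds for any action that preserves a probability measure.

\begin{claim}\label{majority}
Let $z\in L^\times$ be a unit at every place of $\NN\setminus S$. Let $f,f'$ be $T$-invariant functions with values in $[0,1]$ such that $\langle U_zf,f'\rangle=0$. Put $h=\Pi'\Pi f$ and $h'=\Pi'\Pi f'$. If $y,y'\in G_S$ and $y-y'\in zT_S$, then
\[
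\min(U_yh,\,U_{y'}h')<1/k\qquad\text{almost surely.}
\]
\end{claim}

\begin{proof}
Applying $U_{-y'}$, we may assume that $y'=0$. Put $g=U_y\Pi f$ and $g'=\Pi f'$, both with values in $[0,1]$, and let
\[
A=\int_{T_{\NN\setminus S}}U_{zs}\,ds .
\]
Each point $y+zs$ lies in $zT_\NN$, so \eqref{correlation} gives $\langle Ag,g'\rangle=0$.

Decompose $\HH$ according to the characters $\theta=\prod_v\theta_v$ of $R$. On the subspace belonging to $\theta$, the operator $A$ is multiplication by $\prod_v\int_{T_v}\theta_v(zt)\,dt$. This number is $1$ if $\theta$ is trivial. Otherwise it has modulus at most $\lambda$, by Claim \ref{sums}. So $A$ is the identity on the range of $\Pi'$, preserves the orthogonal complement, and has norm at most $\lambda$ there.

Let $E$ be the event that both $\Pi'g=U_yh$ and $\Pi'g'=h'$ are at least $1/k$. Put $\varphi=g/\Pi'g$ and $\varphi'=g'/\Pi'g'$ on $E$, and let both be zero elsewhere. Then $0\le\varphi\le kg$ and $0\le\varphi'\le kg'$. Since $A$ preserves positivity, $\langle A\varphi,\varphi'\rangle=0$. Also $\Pi'\varphi=\one_E$ and $\varphi\le k$, so
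\[
\|\varphi-\one_E\|_2^2=\|\varphi\|_2^2-\PP(E)\le(k-1)\PP(E).
\]
The same holds for $\varphi'$. Therefore
\[
0=\langle A\varphi,\varphi'\rangle\ge\PP(E)-\lambda(k-1)\PP(E),
\]
which forces $\PP(E)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{localglobal}]
Suppose that $K^2$ has a proper $k$-coloring, and put $h_j=\Pi'\Pi f_j$. By \eqref{proper}, we have $\sum_jU_yh_j=1$ for every $y\in G_S$, and Claim \ref{majority} applies with $z=1$ and $f=f'=f_j$. A finite set of vertices of $\Gamma_S$ involves only finitely many of these almost sure statements, so they all hold at some $\omega\in\Omega$. Give each vertex $y$ of the set a color $j$ with $(U_yh_j)(\omega)\ge1/k$. Adjacent vertices then receive different colors. So every finite subgraph of $\Gamma_S$ is $k$-colorable, and by the de Bruijn--Erd\H{o}s theorem \cite{dBE} so is $\Gamma_S$.
\end{proof}

\section{\bf Quadratic fields}

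Suppose that $K\subset\R$ and that all $k$-critical places of $K$ are real. Then $\Gamma_S$ is a power of the Euclidean plane, and its diagonal is a copy of the plane. Theorem \ref{localglobal} gives
\begin{equation}\label{realonly}
\chi(K^2)\le k\quad\Longleftrightarrow\quad\chi(\E^2)\le k .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $d$ be $B$-admissible and $K=\Q(\sqrt d)$. Since $-d\equiv1\pmod8$ is a square in $\Q_2$, no place above $2$ is anisotropic. A place above an odd prime $p$ is unramified in $L$. It is anisotropic exactly when the order of its residue field is $3$ modulo $4$. This requires $p\equiv3\pmod4$ and residue field $\F_p$, and hence $p>B$.

For $k=4,5,6$, the bound $4(k-1)^2-3$ equals $33$, $61$, $97$. The largest primes congruent to $3$ modulo $4$ up to these bounds are $31$, $59$, $83$. So \eqref{realonly} holds for $k\le4$ if $B=31$, for $k\le5$ if $B=59$, and for $k\le6$ if $B=83$. The three statements now follow from $\chi(\E^2)\ge5$, $\chi(\E^2)\ge6$ and $\chi(\E^2)\le7$, respectively.

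The displayed product minus $1$ is $83$-admissible, because $-1$ is a nonresidue modulo each prime $p\equiv3\pmod4$. The other two examples are checked in the appendix.
\end{proof}

When finite critical places are present, Theorem \ref{localglobal} can give exact values. Madore \cite{madore} showed that the planes over $\Q(\sqrt2)$ and $\Q(\sqrt3)$ have chromatic numbers $2$ and $3$. The next two values occur as well.

\begin{claim}\label{exact}
We have $\chi(\Q(\sqrt{83})^2)=4$ and $\chi(\Q(\sqrt{6215})^2)=5$.
\end{claim}

\begin{proof}
The number $83$ is a nonresidue modulo $3$, $7$ and $11$. So the $3$-critical places of $\Q(\sqrt{83})$ are the two real places and the place $v$ above $2$. Here $K_v=\Q_2(\sqrt3)=\Q_2(\sqrt{11})$, since $83\equiv11\equiv3\pmod8$. The Moser spindle has coordinates in $\Q(\sqrt3,\sqrt{11})$. It therefore maps homomorphically to each of the three factors, and so to $\Gamma_S$. Hence three colors do not suffice. On the other hand, $L_v=K_v(\sqrt{-3})$ has residue field $\F_4$, and $T_v\subset\OO_v^\times$. Translating each coset of $\OO_v$ to $\OO_v$ and reducing to $\F_4$ gives a proper $4$-coloring. (Colorings of this kind are known; see \cite{fischer4}.)

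By the table in the appendix, the $4$-critical places of $\Q(\sqrt{6215})$ are the two real places and the place $v$ above $11$. We have $6215=11\cdot565$, and $565$, $3$, $247$ are congruent to $2^2$, $5^2$, $4^2$ modulo $11$. So $K_v=\Q_{11}(\sqrt{11})$, and this field contains $\Q(\sqrt3,\sqrt{11},\sqrt{247})$. The graph of Exoo and Ismailescu \cite{EI}, which is not $4$-colorable, therefore maps to $\Gamma_S$. For the upper bound, Madore \cite[Corollary 3.4 and Lemma 4.5]{madore} proved that $\chi(K^2)\le\chi(\F_{11}^2)\le5$ whenever $K$ has a prime with residue field $\F_{11}$.
\end{proof}

We turn to three dimensions. As in \cite{KKV}, we rotate only the horizontal planes. The final use of density points goes back to Falconer \cite{falconer}.

\begin{proof}[Proof of Theorem \ref{space}]
Put $k=\chi(\E^3)-1$. Take a finite unit distance graph in $\E^3=\C\times\R$ that is not $k$-colorable, with vertices $(\zeta_a,s_a)$, $a\in V$. After a rotation, $r_{ab}=|\zeta_a-\zeta_b|$ is positive for every edge $ab$. Suppose that for arbitrarily large $B$ there is a $B$-admissible $d$ for which $\Q(\sqrt d)^3$ is $k$-colorable. We will $k$-color the graph, a contradiction.

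Choose rational numbers $s'_a$ close to $s_a$, and put $r'_{ab}=\sqrt{1-(s'_a-s'_b)^2}>0$ for each edge. Take $K=\Q(\sqrt d)$ as above, with $B$ larger than $4(k-1)^2$ and than every prime in the numerators and denominators of the rational numbers $(r'_{ab})^2$. Then $S$ consists of the two real places, so $G_S=\C^2$. Each $(r'_{ab})^2$ is totally positive and is a unit at the finite places of $\NN$, all of which are unramified in $L$. It is thus a local norm everywhere. By Hasse's norm theorem it equals $z_{ab}\bar z_{ab}$ for some $z_{ab}\in L$. This element is a unit on $\NN\setminus S$, and both of its components in $G_S$ have modulus $r'_{ab}$.

Let $\Omega$ now be the space of maps $\omega:L\times V\to\{1,\dots,k\}$ such that $\omega(z+tz_{ab},a)\ne\omega(z,b)$ for all $z\in L$, $t\in T$ and edges $ab$. The horizontal planes of $K^3$ at heights $s'_a$ show that $\Omega$ is nonempty. Take an $L\rtimes T$-invariant probability measure on it. Let $f_{a,j}$ be the indicator of $\omega(0,a)=j$, and put $h_{a,j}=\Pi'\Pi f_{a,j}$. Claim \ref{majority} applies to $f_{a,j}$, $f_{b,j}$ and $z_{ab}$.

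The map $\zeta\mapsto U_{(\zeta,\zeta)}h_{a,j}$ from $\C$ to $L^2$ is continuous, so it has a version that is jointly measurable in $\zeta$ and $\omega$. Put
\[
A'_{a,j}=\{\zeta\in\C:(U_{(\zeta,\zeta)}h_{a,j})(\omega)\ge1/k\},
\]
and let $M_r$ denote averaging over circles of radius $r$. By Claim \ref{majority} and Fubini's theorem, we can fix $\omega$ so that almost everywhere on $\C$
\begin{equation}\label{weak}
\sum_j\one_{A'_{a,j}}\ge1\quad\text{for all $a$},\qquad
\one_{A'_{b,j}}\cdot M_{r'_{ab}}\one_{A'_{a,j}}=0\quad\text{for all $j$ and all edges $ab$}.
\end{equation}

Repeat this along a sequence of choices with $s'_a\to s_a$, allowing the field to change. On a subsequence, each $\one_{A'_{a,j}}$ has a weak-$*$ limit $F_{a,j}\ge0$ in $L^\infty(\C)$, and $\sum_jF_{a,j}\ge1$. The Fourier multiplier of $M_r$ is the Bessel function $J_0(2\pi r|\xi|)$, which vanishes at infinity. Hence $M_r$ depends continuously on $r>0$ in the operator norm of $L^2(\C)$, and $\one_\Delta M_r\one_\Delta$ is compact for every disk $\Delta$. We may therefore pass to the limit in \eqref{weak} and obtain
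\[
\langle M_{r_{ab}}(\one_\Delta F_{a,j}),\,\one_\Delta F_{b,j}\rangle=0\qquad\text{for every disk }\Delta.
\]
So the sets $A_{a,j}=\{F_{a,j}>0\}$ satisfy \eqref{weak} with the true radii $r_{ab}$.

By Lebesgue's density theorem there is a $\tau\in\C$ such that each $\zeta_a+\tau$ is a density point of some $A_{a,j}$. Give $a$ such a color $j$. Suppose that both ends of an edge $ab$ receive the color $j$. Let $\varepsilon$ be small, and let $e$ be any vector of length $r_{ab}$ within $\varepsilon$ of $\zeta_a-\zeta_b$. Then at least half of the points $\zeta$ within $\varepsilon$ of $\zeta_b+\tau$ satisfy both $\zeta\in A_{b,j}$ and $\zeta+e\in A_{a,j}$. Integrating over $e$ contradicts \eqref{weak}. So the coloring is proper.
\end{proof}

\section{\bf Comments}

The fields used in the two proofs of 2018 behave differently. The field of Exoo and Ismailescu has a prime with residue field $\F_{11}$, so by Madore's bound its plane has chromatic number exactly $5$. De Grey's field contains $\sqrt7$, so it has no anisotropic place above $2$. By the last row of the table in the appendix, it has none above an odd prime up to $97$ either. Hence \eqref{realonly} gives
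\[
\chi\bigl(\Q(\sqrt3,\sqrt5,\sqrt7,\sqrt{11})^2\bigr)=\chi(\E^2).
\]

We have not decided whether $\chi(\E^2)$ is $6$ or $7$, but Theorem \ref{main} turns this into a question about integers. Fix an $83$-admissible $d$. Clearing denominators shows that $\chi(\E^2)$ is the largest chromatic number, over $n\ge1$, of the graph on $\Z^4$ in which adjacent points differ by a solution of
\[
x_1^2+x_2^2+d(y_1^2+y_2^2)=n^2,\qquad x_1y_1+x_2y_2=0 .
\]
Our proof gives no bound on $n$, or on the order of a $6$-chromatic graph. Can Claim \ref{rigidity} be made quantitative? And what is the least $d$ for which $\Q(\sqrt d)^2$ needs five colors, or six?

For $k\le3$, a product of finitely many graphs is $k$-colorable only if one of the factors is \cite{ES}. For these $k$, Theorem \ref{localglobal} therefore says that $K^2$ is $k$-colorable if and only if some $K_v^2$ is. The statement about products fails for general $k$ \cite{shitov}, but our factors are very special graphs. Is it always true that $\chi(K^2)=\min_v\chi(K_v^2)$?

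\section{\bf Appendix}

The numbers $2351$, $6215$ and $30623$ are all congruent to $7$ modulo $8$. The first three rows below give the residues of these numbers that were used above. The last row selects one of $3,5,7,11$ for each prime. Apart from the single zero, every entry is a quadratic nonresidue modulo the prime at the head of its column.

\[
\begin{array}{l|ccccccccccccc}
p&3&7&11&19&23&31&43&47&59&67&71&79&83\\ \hline
2351\bmod p&2&6&8&14&5&26\\
6215\bmod p&2&6&0&2&5&15\\
30623\bmod p&2&5&10&14&10&26&7&26&2\\
\text{de Grey's field}&5&3&7&3&5&3&3&5&11&3&7&3&5
\end{array}
\]

\end{document}
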